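\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Entropy of semiclassical measures and the three lines theorem]{Entropy of semiclassical measures in nonpositive curvature via the three lines theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Rivi\`ere's inequality
$$h_{KS}(\mu,g)\geq \frac{1}{2}\int_{S^*M}\chi^+(\rho)\,d\mu(\rho)$$
for semiclassical measures $\mu$ on a compact surface of nonpositive curvature. We apply Hadamard's three lines theorem to a matrix element of a damped propagator, which is estimated by following spherical waves on the universal cover. The proof works unchanged in every dimension, with $\chi^+$ the sum of the positive Lyapunov exponents.
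\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact $\mathcal C^\infty$ Riemannian manifold without boundary, of dimension $d\geq2$, and let $g^t$ be the geodesic flow on its unit cotangent bundle $S^*M$. Consider a sequence of eigenfunctions
$$-\hbar^2\Delta\psi_\hbar=\psi_\hbar,\qquad \|\psi_\hbar\|_{L^2(M)}=1,\qquad\hbar\to0.$$
After extraction of a subsequence, there is a measure $\mu$ such that
$$\forall a\in\mathcal C_c^\infty(T^*M),\qquad\langle\Op_\hbar(a)\psi_\hbar,\psi_\hbar\rangle\longrightarrow\int a\,d\mu,$$
where $\Op_\hbar$ denotes a semiclassical quantization. Such a limit is called a semiclassical measure. It is a $g^t$-invariant probability measure carried by $S^*M$~\cite{Zw}. In negative curvature, the Quantum Unique Ergodicity conjecture~\cite{RS} predicts that $\mu$ is the Liouville measure. Anantharaman~\cite{An} proved that it has positive entropy. A recent survey of the subject is~\cite{No}.

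\subsection{Kolmogorov-Sinai entropy}

Write $h_{KS}(\mu,g)$ for the entropy of $\mu$ (see appendix~\ref{a:entropy}) and $\chi^+(\rho)$ for the sum of the positive Lyapunov exponents at $\rho$, counted with multiplicity. On a surface, $\chi^+$ is the upper Lyapunov exponent. Ruelle's inequality~\cite{Ru} bounds $h_{KS}(\mu,g)$ from above by $\int\chi^+d\mu$. In the other direction, Anantharaman, Koch and Nonnenmacher~\cite{AN,AKN} showed that semiclassical measures of an Anosov manifold satisfy
$$h_{KS}(\mu,g)\geq\int_{S^*M}\chi^+d\mu-\frac{(d-1)\lambda_{\max}}{2},$$
where $\lambda_{\max}$ is the maximal expansion rate of the flow. It was conjectured in~\cite{AN} that the right-hand side can be replaced by $\frac12\int\chi^+d\mu$. Rivi\`ere proved this for Anosov surfaces~\cite{R1}, and then for surfaces of nonpositive curvature~\cite{R2}. We give a different proof of the latter result, in the following form.

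\begin{theo}\label{t:main}
Suppose that $M$ has nonpositive sectional curvature. Then every semiclassical measure $\mu$ satisfies
$$h_{KS}(\mu,g)\geq\frac12\int_{S^*M}\chi^+(\rho)\,d\mu(\rho).$$
\end{theo}

The case $d=2$ is the main theorem of~\cite{R2}. To our knowledge, the statement for all nonpositively curved manifolds of dimension $d\geq3$ is new.

The proof in~\cite{R1,R2} applies an entropic uncertainty principle to quantum partitions stopped at a local Ehrenfest time. It then returns to fixed times by means of a suspension flow, a calculus for long products of pseudodifferential operators, an approximate subadditivity property and Abramov's formula. None of these steps is needed here. We add to the generator of the Schr\"odinger flow a term $zB$, where $B$ is an observable and $z\in\mathbb C$, and we study one holomorphic function of $z$. For imaginary $z$ it is bounded by $1$, by unitarity. For $\Re z=1$ it is bounded by a dispersive estimate. Its derivative at $0$ is the elapsed time multiplied by $\langle B\psi_\hbar,\psi_\hbar\rangle$, and the three lines theorem bounds this derivative. The derivative formula is exact at all times, so the Ehrenfest time plays no role. It remains to choose $B$ so that its mean value detects the entropy.

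Several ingredients have antecedents. Complex interpolation already underlies the uncertainty principle of Maassen and Uffink~\cite{MU} used in~\cite{AN,AKN,R1,R2}. Lemma~\ref{l:interp} is modelled on the way Sutter, Berta and Tomamichel~\cite{SBT} interpolate products of arbitrarily many matrices. Theorem~\ref{t:est} is a variant of the pressure bounds of Nonnenmacher and Zworski~\cite{NZ} and Schenck~\cite{Sc}, which descend from the dispersive estimates of~\cite{An,AN}. We prove it directly on the universal cover, an approach that goes back to B\'erard~\cite{Be} (see also~\cite{IV}). Lemma~\ref{l:weight} combines the duality between entropy and pressure~\cite[Chapter~9]{Wa} with Manning's comparison of volume growth and entropy~\cite{Ma}. The new point is that interpolation turns a pressure bound for damped waves into an entropy bound for undamped eigenfunctions.

\begin{rema}
Besides textbook material, we quote two classical facts: the continuity of the unstable Riccati solution (paragraph~\ref{ss:geom}) and the short-time form of the smoothed spectral projector, which holds on every compact manifold (paragraph~\ref{ss:sph}). No result of~\cite{An,AN,AKN,R1,R2} is used. We make no claim about manifolds having some positive curvature, since lemma~\ref{l:temp} relies on the convexity of spheres.
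\end{rema}

\subsection{Organization of the article}

Section~\ref{s:classical} recalls the geometry and attaches a continuous weight to an invariant measure. Section~\ref{s:proof} derives theorem~\ref{t:main} from the interpolation lemma and the main estimate. That estimate is proved in section~\ref{s:est}. The appendix collects what we need about entropy and Lyapunov exponents.

\section{Classical setting}\label{s:classical}

From now on $M$ has nonpositive curvature.

\subsection{Spheres and the unstable Riccati solution}\label{ss:geom}

For $y\in M$, let $\widetilde M_y$ be the space $T_yM$ with the metric pulled back by $p:=\exp_y$. By the Cartan-Hadamard theorem, $p$ is the universal Riemannian covering of the component of $y$. Let $r$ be the distance to the origin in $\widetilde M_y$. Away from the origin, set
$$X:=\nabla r,\qquad S:=\nabla X,$$
and let $\rho_x\in S^*M$ be the image under $p$ of the covector $(x,dr(x))$. When $x$ follows the flow of $X$, the point $\rho_x$ follows the geodesic flow. If $-\kappa^2<0$ is a lower bound for the curvature, the comparison theorems give
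\begin{equation}\label{e:hess}
0\leq S\leq\kappa\coth(\kappa r),
\end{equation}
and balls of radius $t$ in $\widetilde M_y$ have volume at most $Ce^{(d-1)\kappa t}$.

Lift $\rho\in S^*M$ to the universal cover, and consider the sphere of radius $T$ centred at the base point of $g^{-T}\rho$. As $T\to+\infty$, its second fundamental form at the base point of $\rho$ decreases to a symmetric operator $U^u(\rho)\geq0$. This is the unstable solution of the Riccati equation, and it depends continuously on $\rho$~\cite{HI,Eb}. Put $\lambda^u:=\tr U^u$. Since $\Delta r=\tr S$, the monotonicity in $T$ gives
\begin{equation}\label{e:compare}
\Delta r(x)\geq\lambda^u(\rho_x).
\end{equation}
Moreover, for every invariant probability measure $\mu$,
\begin{equation}\label{e:lyap}
\int\lambda^u\,d\mu=\int\chi^+d\mu .
\end{equation}
This identity is classical~\cite{FM}; its short proof is recalled in the appendix.

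\subsection{A weight adapted to the entropy}

The next lemma is the only place where entropy enters.

\begin{lemm}\label{l:weight}
Let $\mu$ be an invariant probability measure on $S^*M$ and let $\epsilon>0$. There are a continuous function $f:S^*M\to\mathbb R$ and a constant $C$ such that
$$\int f\,d\mu\geq-h_{KS}(\mu,g)-\epsilon$$
and, for all $y\in M$ and $t\geq0$,
\begin{equation}\label{e:weight}
\int_{\{x\in\widetilde M_y\,:\ t\leq r(x)\leq t+1\}}\exp\left(\int_0^tf(g^{-s}\rho_x)\,ds\right)dx\leq C.
\end{equation}
\end{lemm}

\begin{proof}
Fix $\delta>0$ smaller than the injectivity radius of $M$. Choose a finite Borel partition $\mathcal O$ of $S^*M$ whose atoms have $\mu$-negligible boundaries. Take it so fine that two orbits starting in the same atom have base points at distance less than $\delta$ for all times in $[0,1]$. For $m\geq1$, let $\mathcal Q:=\bigvee_{k=0}^{m-1}g^{-k}\mathcal O$, and let $\mathcal Q(\rho)$ be the atom containing $\rho$. Define
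$$q(Q):=\frac12\left(\mu(Q)+\frac1{\#\mathcal Q}\right)\quad(Q\in\mathcal Q),\qquad f_0(\rho):=\frac1m\log q(\mathcal Q(\rho)).$$
The numbers $q(Q)$ are positive and have sum $1$. By~\eqref{e:ks}, we can fix $m$ so large that
$$\int f_0\,d\mu\geq-\frac{H(\mu,\mathcal Q)+\log2}{m}\geq-h_{KS}(\mu,g)-\frac\epsilon2.$$
The function $f_0$ is bounded, and continuous at $\mu$-almost every point. So the continuous functions $\inf_{\rho'}\{f_0(\rho')+k\dist(\cdot,\rho')\}\leq f_0$ converge to $f_0$ in $L^1(\mu)$ as $k\to\infty$. Let $f$ be one of them with $\int f\,d\mu\geq\int f_0\,d\mu-\epsilon/2$.

To prove~\eqref{e:weight}, let $n$ be the least integer with $(n-1)m\geq t+1$. For $x$ in the shell $\{t\leq r\leq t+1\}$, let $\theta_x:=g^{-r(x)}\rho_x\in S_y^*M$. The exponent in~\eqref{e:weight} is the integral of $f(g^\tau\theta_x)$ over $\tau\in[r(x)-t,r(x)]$. This interval lies in $[-m,(n-1)m]$, where its complement has length at most $2m+1$. Up to an additive constant independent of $x,y,t$, the exponent is therefore at most
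$$\int_{-m}^{(n-1)m}f_0(g^\tau\theta_x)\,d\tau=\frac1m\int_{-m}^0\log W_s(x)\,ds,\qquad W_s(x):=\prod_{j=0}^{n-1}q\big(\mathcal Q(g^{s+jm}\theta_x)\big).$$
By Jensen's inequality, it suffices to bound the integral of $W_s$ over the shell, uniformly in $s\in[-m,0]$.

Fix $s$ and atoms $Q_0,\dots,Q_{n-1}$. Consider the set of points $x$ of the shell such that $g^{s+jm}\theta_x\in Q_j$ for all $j$. If $x$ and $x'$ belong to it, the geodesics of $M$ issued from $\theta_x$ and $\theta_{x'}$ stay at distance less than $\delta$ on $[s,s+nm]\supset[0,t+1]$. Their lifts from the origin of $\widetilde M_y$ do the same on $[0,t+1]$, by continuity, because two points at distance exactly $\delta$ project to points at distance $\delta$. Thus our set has diameter at most $1+\delta$, and its volume is bounded by a constant $C'$. The integral of $W_s$ is then at most
$$C'\sum_{Q_0,\dots,Q_{n-1}}q(Q_0)\cdots q(Q_{n-1})=C'.\qedhere$$
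\end{proof}

\section{Proof of theorem~\ref{t:main}}\label{s:proof}

\subsection{An interpolation inequality}

Scalar products are linear in the first variable.

\begin{lemm}\label{l:interp}
Let $P$ and $B$ be self-adjoint operators on a finite-dimensional Hilbert space, and let $\psi$ be a unit vector with $P\psi=0$. Let $t,\beta,\epsilon,R$ be positive numbers with $\epsilon R^2\geq\|B\|$, and set
$$F(z):=\langle e^{t(-iP+zB)}\psi,\psi\rangle.$$
If $|F(1+i\eta)|\leq e^{\beta t}$ for all $\eta\in[-R,R]$, then $\langle B\psi,\psi\rangle\leq\beta+\epsilon$.
\end{lemm}

\begin{proof}
A solution of $u'=(-iP+zB)u$ satisfies $\frac{d}{dt}\|u\|^2=2(\Re z)\langle Bu,u\rangle$. Hence
\begin{equation}\label{e:apriori}
\|e^{t(-iP+zB)}\|\leq e^{t\|B\|\Re z}\qquad(\Re z\geq0).
\end{equation}
The entire function $G(z):=e^{\epsilon tz^2}F(z)$ is thus bounded on the strip $0\leq\Re z\leq1$, and $|G|\leq1$ on the imaginary axis. We also have
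$$|G(1+i\eta)|=e^{\epsilon t(1-\eta^2)}|F(1+i\eta)|\leq e^{(\beta+\epsilon)t},$$
by assumption if $|\eta|\leq R$, and by~\eqref{e:apriori} otherwise. The three lines theorem gives $|G(\sigma)|\leq e^{(\beta+\epsilon)t\sigma}$ for $0\leq\sigma\leq1$. As $G(0)=1$, this forces $\Re G'(0)\leq(\beta+\epsilon)t$. Finally, Duhamel's formula and $P\psi=0$ give
$$G'(0)=F'(0)=\int_0^t\langle e^{-i(t-s)P}Be^{-isP}\psi,\psi\rangle\,ds=t\langle B\psi,\psi\rangle.\qedhere$$
\end{proof}

\subsection{The damped propagator}\label{ss:damped}

Let $(\psi_\hbar)$ be a sequence of eigenfunctions with semiclassical measure $\mu$. Set
$$P:=\frac{-\hbar^2\Delta-1}{2\hbar},\qquad\Pi:=\mathbf 1_{[-1,1]}(\hbar P).$$
The projector $\Pi$ has finite rank, $P\psi_\hbar=0$ and $\Pi\psi_\hbar=\psi_\hbar$.

It is enough to use differential operators as observables. Call \emph{polynomial symbol} a finite sum of functions $\varphi(x)\,\xi(Y_1)\cdots\xi(Y_k)$ on $T^*M$, where $k\geq0$, the function $\varphi$ is smooth and real, and the $Y_j$ are smooth real vector fields. By the Stone-Weierstrass theorem, polynomial symbols are dense in $\mathcal C^0(S^*M,\mathbb R)$. Given such a symbol $a$, replace each $\xi(Y_j)$ by $-i\hbar Y_j$, and let $A$ be the symmetric part of the resulting operator. It is a semiclassical differential operator with principal symbol $a$. We put
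$$B:=\Pi A\Pi,$$
and view it as an operator on the range of $\Pi$.

Elliptic regularity gives $\|\Pi\|_{L^2\to H^k}=O(\hbar^{-k})$ for every $k\geq 0$. So there is a constant $C_A>0$ such that, for $\hbar\leq1$,
\begin{equation}\label{e:CA}
\|B\|\leq\|\Pi A\|=\|A\Pi\|\leq C_A .
\end{equation}
Take $\vartheta\in\mathcal C_c^\infty(\mathbb R)$ with $\vartheta(1)=1$. Then $A\psi_\hbar=A\vartheta(-\hbar^2\Delta)\psi_\hbar$, and $A\vartheta(-\hbar^2\Delta)=\Op_\hbar(a\,\vartheta(|\xi|^2))+O_{L^2\to L^2}(\hbar)$ by the functional calculus~\cite[Chapter~14]{Zw}. Therefore
\begin{equation}\label{e:limit}
\langle B\psi_\hbar,\psi_\hbar\rangle=\langle A\psi_\hbar,\psi_\hbar\rangle\longrightarrow\int a\,d\mu.
\end{equation}

Here is the main estimate, which is proved in section~\ref{s:est}.

\begin{theo}\label{t:est}
Let $f$ be a continuous function satisfying~\eqref{e:weight}, and let $a$ be a polynomial symbol with $a\leq f+\frac12\lambda^u$ on $S^*M$. Fix $\mathcal K,R>0$. For $\hbar$ small enough, $t=\mathcal K|\log\hbar|$, $\Re z=1$ and $|\Im z|\leq R$, one has
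$$\left|\langle e^{t(-iP+zB)}\psi_\hbar,\psi_\hbar\rangle\right|\leq\hbar^{-2d}.$$
\end{theo}

The value $2d$ is unimportant. What matters is that it does not depend on $\mathcal K$.

\subsection{The conclusion}

Fix $\epsilon>0$ and let $f$ be given by lemma~\ref{l:weight}. Since $\lambda^u$ is continuous, there is a polynomial symbol $a$ such that
$$f+\tfrac12\lambda^u-\epsilon\leq a\leq f+\tfrac12\lambda^u\quad\text{on }S^*M.$$
Set $R:=\sqrt{C_A/\epsilon}$ and let $\mathcal K>0$. By theorem~\ref{t:est}, for small $\hbar$ we may apply lemma~\ref{l:interp} on the range of $\Pi$, with $t=\mathcal K|\log\hbar|$ and $\beta=2d/\mathcal K$. We obtain
$$\langle B\psi_\hbar,\psi_\hbar\rangle\leq\frac{2d}{\mathcal K}+\epsilon.$$
Let $\hbar\to0$ and then $\mathcal K\to\infty$. By~\eqref{e:limit} and~\eqref{e:lyap},
$$\epsilon\geq\int a\,d\mu\geq\int f\,d\mu+\frac12\int\lambda^u\,d\mu-\epsilon\geq-h_{KS}(\mu,g)+\frac12\int\chi^+d\mu-2\epsilon.$$
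As $\epsilon$ is arbitrary, theorem~\ref{t:main} follows.\qed

\section{Proof of the main estimate}\label{s:est}

We write $\psi_\hbar$ as a superposition of spherical waves and propagate each of them by the WKB method. The order $N$ of the approximation will be chosen at the end, in terms of $\mathcal K$. Constants denoted by $C$ may depend on $M,f,A,R$ and $N$. They are uniform in $t\geq0$ and in the \emph{parameters}
$$y\in M,\qquad\hbar\in(0,1],\qquad z\in1+i[-R,R].$$

\subsection{Decomposition into spherical waves}\label{ss:sph}

We use the following standard consequence of the short-time parametrix for the wave group; see~\cite[Lemma~5.1.3]{So}, or~\cite[Lemma~2.3]{BGT} together with a partition of unity.

\emph{There are numbers $0<r_0<r_1<1$, smaller than the injectivity radius, and a Schwartz function $\zeta$ with $\zeta(0)=1$, having the following property. For each $N$, the operator $\zeta(\sqrt{-\Delta}-\hbar^{-1})$ is, up to $O_{L^2\to L^2}(\hbar^N)$, an integral operator with kernel
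$$\hbar^{-\frac{d-1}2}e^{-i\dist(x,y)/\hbar}\,\overline{b_\hbar(x,y)},$$
where $b_\hbar$ is bounded in $\mathcal C^\infty(M\times M)$ and supported in $\{r_0<\dist(x,y)<r_1\}$.}

This operator fixes $\overline{\psi_\hbar}$. Taking complex conjugates and applying $\Pi$, we get
\begin{equation}\label{e:decomp}
\psi_\hbar=\hbar^{-\frac{d-1}2}\int_M\psi_\hbar(y)\,\Pi e_y\,dy+O_{L^2}(\hbar^N),\qquad e_y(x):=e^{i\dist(x,y)/\hbar}\,b_\hbar(x,y).
\end{equation}

\subsection{Polynomial bounds along the rays}

The lift of $e_y$ will travel in the region
$$\Omega:=\{(t,x)\in[0,\infty)\times\widetilde M_y:\ r_0\leq r(x)-t\leq r_1\}.$$
This region is the union of the integral curves of $\partial_t+X$ issued from $\Omega\cap\{t=0\}$, which we call rays. Let $\nabla$ be the covariant derivative in $x$. A smooth function or tensor $T$ on $\Omega$, depending on the parameters, is called \emph{tempered} if for each $k\geq0$ there is $C_k$ such that
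$$|\nabla^kT|\leq C_k(1+t)^{C_k}\quad\text{on }\Omega,$$
uniformly in the parameters. Lifts of smooth tensors on $M$ are tempered. The class is stable under sums, products, contractions and $\nabla$. A differential operator $\sum_{j\leq k}T_j\cdot\nabla^j$ is called tempered if its coefficients $T_j$ are. Such an operator preserves tempered functions.

\begin{lemm}\label{l:temp}
\emph{(i)} The vector field $X$ is tempered.

\emph{(ii)} Let $c$ be a smooth function on $\Omega$. Suppose that $(\partial_t+X)c$ is tempered and that each $\nabla^kc(0,\cdot)$ is bounded uniformly in the parameters. Then $c$ is tempered.
\end{lemm}

\begin{proof}
The Lie derivative of a covariant $k$-tensor $T$ along $X$ is
$$\mathcal L_XT(v_1,\dots,v_k)=\nabla_XT(v_1,\dots,v_k)+\sum_{j=1}^kT(v_1,\dots,Sv_j,\dots,v_k).$$
Since $S$ is symmetric and nonnegative, $\langle(\mathcal L_X-\nabla_X)T,T\rangle\geq0$. It follows that $(\partial_t+X)|T|^2\leq2|T|\,|(\partial_t+\mathcal L_X)T|$. Along each ray, we thus have
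\begin{equation}\label{e:ray}
|T|(t)\leq|T|(0)+\int_0^t|(\partial_t+\mathcal L_X)T|(s)\,ds.
\end{equation}
Next, let $c$ be a function, which we may assume real. The Leibniz rule applied to $Xc=\langle\nabla r,\nabla c\rangle$ reads
\begin{equation}\label{e:leibniz}
\nabla^k(Xc)(v_1,\dots,v_k)=\sum_{I\subset\{1,\dots,k\}}\left\langle\nabla^{|I|}_{v_I}\nabla r,\ \nabla^{k-|I|}_{v_{I^c}}\nabla c\right\rangle.
\end{equation}
By the Ricci identity, permuting the arguments of $\nabla^jc$ changes it by contractions of the curvature tensor, or of its derivatives, with tensors $\nabla^lc$, $1\leq l\leq j-2$. Consequently the terms of~\eqref{e:leibniz} with $|I|\leq1$ add up to $\mathcal L_X\nabla^kc$, modulo curvature terms that involve only $\nabla r$, $\nabla^2r$ and the $\nabla^lc$ with $1\leq l<k$.

(i) The tensors $\nabla r$ and $\nabla^2r$ are bounded on $\Omega$, by~\eqref{e:hess}. At $t=0$, each $\nabla^kr$ is bounded uniformly in $y$, because $\dist$ is smooth on the compact set $\{r_0\leq\dist\leq r_1\}\subset M\times M$. Take $c=r$ and $k\geq3$ in~\eqref{e:leibniz}. The left-hand side vanishes, as $Xr=1$. The terms with $|I|\geq k-1$ repeat those with $|I|\leq1$, and the terms with $2\leq|I|\leq k-2$ contain only derivatives of $r$ of order less than $k$. Hence $2\mathcal L_X\nabla^kr$ is a polynomial expression in the curvature, its derivatives, and the $\nabla^lr$ with $1\leq l<k$. By~\eqref{e:ray} and induction on $k$, every $\nabla^kr$ is bounded by a polynomial in $t$.

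(ii) The terms of~\eqref{e:leibniz} with $|I|\geq2$ contain only derivatives of $c$ of order less than $k$. Using (i), we see that $(\partial_t+\mathcal L_X)\nabla^kc-\nabla^k(\partial_t+X)c$ is a linear expression in the $\nabla^lc$, $l<k$, with tempered coefficients. We conclude again by~\eqref{e:ray} and induction, starting from $k=0$.
\end{proof}

\subsection{Evolution of a spherical wave}

The differential operators $P$ and $A$ lift to $\widetilde M_y$, where we keep the same names. From $|\nabla r|=1$ and $e^{-ir/\hbar}(-i\hbar Y)e^{ir/\hbar}=Yr-i\hbar Y$, we obtain
\begin{equation}\label{e:conj}
e^{-ir/\hbar}(-iP)e^{ir/\hbar}=-X-\frac12\Delta r+\frac{i\hbar}2\Delta,\qquad e^{-ir/\hbar}Ae^{ir/\hbar}=a(\rho_x)+\hbar\mathcal D_0.
\end{equation}
By lemma~\ref{l:temp}(i), the functions $\Delta r$ and $a(\rho_x)$ and the operator $\mathcal D_0$ are tempered. Define $\Phi$ and $w$ on $\Omega$ by
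$$(\partial_t+X)\Phi=z\,a(\rho_x)-\frac12\Delta r,\qquad\Phi(0,\cdot)=0,\qquad w:=e^{ir/\hbar+\Phi}.$$
The function $\Phi$ is tempered by lemma~\ref{l:temp}(ii). Since $\Re z=1$, inequality~\eqref{e:compare} and the assumption on $a$ give $(\partial_t+X)\Re\Phi\leq f(\rho_x)$. Hence
\begin{equation}\label{e:w}
|w(t,x)|\leq\exp\left(\int_0^tf(g^{-s}\rho_x)\,ds\right).
\end{equation}
Conjugation by $e^\Phi$ preserves tempered operators. So~\eqref{e:conj} shows that $w^{-1}Pw$ is tempered and that
$$w^{-1}(\partial_t+iP-zA)w=\partial_t+X-\hbar\mathcal D,$$
where $\mathcal D:=e^{-\Phi}(\frac i2\Delta+z\mathcal D_0)e^{\Phi}$ is tempered.

We now solve the transport equations
$$(\partial_t+X)c_0=0,\quad c_0(0,x)=b_\hbar(p(x),y),\qquad(\partial_t+X)c_j=\mathcal Dc_{j-1},\quad c_j(0,\cdot)=0\quad(1\leq j<N).$$
By lemma~\ref{l:temp}(ii), each $c_j$ is tempered. It is supported on the rays issued from the support of $c_0(0,\cdot)$, so it extends smoothly by zero outside $\Omega$. The function $\tilde u:=w\sum_{j<N}\hbar^jc_j$ satisfies
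\begin{equation}\label{e:wkb}
(\partial_t+iP-zA)\tilde u=-\hbar^Nw\,\mathcal Dc_{N-1}.
\end{equation}

To return to $M$, let $p_*$ denote summation over the fibres of $p$, acting on compactly supported functions. It commutes with $P$ and $A$ and does not increase $L^1$ norms. For every tempered function $c$, extended by zero outside $\Omega$, we have at time $t$
\begin{equation}\label{e:push}
\|p_*(wc)\|_{L^1(M)}\leq C(1+t)^C,\qquad\|p_*(wc)\|_{L^2(M)}\leq Ce^{\Lambda t}.
\end{equation}
Here $C$ depends on $c$, but $\Lambda\geq1$ depends only on $M$ and $f$. The first bound follows from~\eqref{e:w} and~\eqref{e:weight}. For the second, note that $|w|\leq e^{t\max f}$ and that, by volume comparison, a fibre of $p$ has $O(e^{(d-1)\kappa t})$ points in $\{r\leq t+1\}$. Thus $\Lambda:=\max|f|+(d-1)\kappa+1$ is suitable.

Set $u:=p_*\tilde u$, so that $u(0)=e_y$. Apply~\eqref{e:push} to $\tilde u$, to the right-hand side of~\eqref{e:wkb}, and to $P^N\tilde u$, which is also the product of $w$ and a tempered function. This gives
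\begin{gather}
\|u(t)\|_{L^1}\leq C(1+t)^C,\label{e:L1}\\
\|(\partial_t+iP-zA)u(t)\|_{L^2}\leq C\hbar^Ne^{\Lambda t},\label{e:err1}\\
\|(1-\Pi)u(t)\|_{L^2}\leq\|(\hbar P)^Nu(t)\|_{L^2}\leq C\hbar^Ne^{\Lambda t}.\label{e:err2}
\end{gather}

\subsection{The conclusion}

Let $L:=-iP+zB$, acting on the range of $\Pi$. By~\eqref{e:apriori} and~\eqref{e:CA}, we have $\|e^{sL}\|\leq e^{C_As}$ for $s\geq0$. Since $\Pi$ commutes with $P$,
$$(\partial_t-L)\Pi u=\Pi(\partial_t+iP-zA)u+z\,\Pi A(1-\Pi)u.$$
By~\eqref{e:CA}, \eqref{e:err1} and~\eqref{e:err2}, the right-hand side has $L^2$ norm at most $C\hbar^Ne^{\Lambda t}$. Duhamel's formula then yields
$$\|e^{tL}\Pi e_y-\Pi u(t)\|_{L^2}\leq C\hbar^Ne^{(\Lambda+C_A)t}.$$
Neither $\Lambda$ nor $C_A$ depends on $N$. We may therefore fix $N\geq\mathcal K(\Lambda+C_A)$, and the last error is $O(1)$ at time $t=\mathcal K|\log\hbar|$. The Sobolev inequality gives $\|\psi_\hbar\|_{L^\infty}\leq C\|\psi_\hbar\|_{H^d}\leq C\hbar^{-d}$. Combining this with~\eqref{e:L1}, we find, uniformly in $y$ and $z$,
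$$|\langle e^{tL}\Pi e_y,\psi_\hbar\rangle|\leq\|u(t)\|_{L^1}\|\psi_\hbar\|_{L^\infty}+C\leq C\hbar^{-d}(1+t)^C.$$
Finally, we insert~\eqref{e:decomp}. Its remainder contributes $O(\hbar^Ne^{C_At})=O(1)$, and $\|\psi_\hbar\|_{L^1}\leq C$. Hence
$$|\langle e^{tL}\psi_\hbar,\psi_\hbar\rangle|\leq C\hbar^{-\frac{3d-1}2}(1+\mathcal K|\log\hbar|)^C,$$
which is less than $\hbar^{-2d}$ for small $\hbar$. This proves theorem~\ref{t:est}.\qed

\appendix

\section{Kolmogorov-Sinai entropy and Lyapunov exponents}\label{a:entropy}

Let $\mu$ be an invariant probability measure on $S^*M$. The entropy of a finite Borel partition $\mathcal Q$ is $H(\mu,\mathcal Q):=-\sum_{Q\in\mathcal Q}\mu(Q)\log\mu(Q)$. The Kolmogorov-Sinai entropy is
\begin{equation}\label{e:ks}
h_{KS}(\mu,g):=\sup_{\mathcal O}\lim_{m\to\infty}\frac1mH\Big(\mu,\bigvee_{k=0}^{m-1}g^{-k}\mathcal O\Big),
\end{equation}
where $\mathcal O$ ranges over the finite Borel partitions~\cite{Wa}. It is finite by Ruelle's inequality.

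We finish with the proof of~\eqref{e:lyap}. The pairs $(J,J')$, for $J$ a Jacobi field orthogonal to a geodesic, form an invariant symplectic subbundle $\mathcal N\subset TS^*M$, complementary to the flow direction. Since $U^u$ is a symmetric solution of the Riccati equation, its graph $E^u=\{J'=U^uJ\}$ is an invariant Lagrangian subbundle of $\mathcal N$. On $E^u$, the norm of $(J,J')$ is comparable to $|J|$, which is nondecreasing because $U^u\geq0$. So the Lyapunov exponents of $E^u$ are nonnegative. The symplectic form identifies $\mathcal N/E^u$ with the dual of $E^u$, so the remaining exponents of $\mathcal N$ are their opposites. By the theorem of Oseledets, $\chi^+$ is therefore almost everywhere the growth rate of the determinant on $E^u$. By Liouville's formula for the equation $J'=U^uJ$, this rate is $\lim_{t\to\infty}\frac1t\int_0^t\lambda^u(g^s\rho)\,ds$. Integrating with respect to $\mu$ gives~\eqref{e:lyap}.

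\end{document}
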